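\documentclass{article}

\title{A positive proportion of integers are sums of a square, a cube and a sixth power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ee}{\mathbf{e}}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We prove that the integers of the form $x^2+y^3+z^6$, with $x,y,z$ positive, have positive lower density. Earlier lower bounds for the number of such integers up to $X$ rest on the mean value of the Erd\H{o}s--Hooley Delta function, and fall short by a power of $\log\log X$. We obtain the correct order of magnitude for the mean square of the number of representations. This is a special case of a theorem on divisors of differences in a sequence with positive level of distribution.
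\end{abstract}

\section{Introduction and history}
Given integers $2\le a\le b\le c$, let $R_{a,b,c}(n)$ be the number of solutions of $n=x^a+y^b+z^c$ in positive integers, and let $V_{a,b,c}(X)$ be the number of $n\le X$ with $R_{a,b,c}(n)>0$. The sum of $R_{a,b,c}(n)$ over $n\le X$ has order $X^{1/a+1/b+1/c}$. Hence
\begin{equation}\label{eq:dens}
V_{a,b,c}(X)\gg X
\end{equation}
requires $1/a+1/b+1/c\ge 1$. Equality holds for exactly three triples: $(2,3,6)$, $(2,4,4)$ and $(3,3,3)$. For these critical triples \eqref{eq:dens} is expected to hold, and by the Cauchy--Schwarz inequality it would follow from
\begin{equation}\label{eq:second}
\sum_{n\le X}R_{a,b,c}(n)^2\ll X.
\end{equation}
To our knowledge, neither estimate has been established for any of the three. We prove both for $(2,3,6)$.

\subsection{The circle method}
Roth \cite{Roth} showed that almost all positive integers have the form $x^2+y^3+z^4$, and Vaughan \cite{Vau80} did the same for $x^2+y^3+z^5$. At the next exponent the equation underlying \eqref{eq:second} lies on the square-root barrier. Its diagonal solutions are as numerous as the solutions predicted by the major arcs, so the minor arcs have to be estimated with no loss at all. For three cubes a power of $X$ is still missing; see Wooley \cite{Woo}, who proved $V_{3,3,3}(X)\gg X^{0.917}$.

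\subsection{Hooley's approach}\label{sec:hooley}
When one of the powers is a square, the equation can be factored. For $(2,3,6)$ it reads
\[ (x_2-x_1)(x_2+x_1)=y_1^3-y_2^3+z_1^6-z_2^6 .\]
One must therefore count the divisors of the right-hand side that are close to $\sqrt X$. Hooley \cite{Hoo79} treated problems of this kind by discarding the location of the divisors, that is, by using
\[ \Delta(n):=\max_{t\in\RR}\#\{d\mid n:\ e^t<d\le e^{t+1}\}.\]
The mean of $\Delta$ over a sequence is governed by small primes, so a small level of distribution is enough to bound it. This approach to sums of powers was developed by Tenenbaum \cite{Ten86}, Robert \cite{Rob}, and La Bret\`eche and Tenenbaum \cite{BT22,BT24}.

\subsection{The mean value of \texorpdfstring{$\Delta$}{Delta}}
Hooley proved that the mean of $\Delta$ on $[1,X]$ is $O((\log X)^{4/\pi-1})$, and Tenenbaum \cite{Ten85} reduced this to $(\log X)^{o(1)}$. Koukoulopoulos and Tao \cite{KT} reached a power of $\log\log X$. By a refinement due to La Bret\`eche and Tenenbaum \cite{BT23}, and a lower bound due to Ford, Koukoulopoulos and Tao \cite{FKT}, one has
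\begin{equation}\label{eq:delta}
(\log\log X)^{1.35}\ll \frac1X\sum_{n\le X}\Delta(n)\ll(\log\log X)^{5/2}.
\end{equation}
La Bret\`eche and Tenenbaum \cite{BT24} transferred the upper bound to polynomial values. For the critical triples containing a square this gives \eqref{eq:dens} and \eqref{eq:second} up to a power of $\log\log X$, and these are the best results we know of. The lower bound in \eqref{eq:delta} shows that no estimate for the mean of $\Delta$ can remove the remaining loss.

\subsection*{Conventions}
The letter $p$ denotes a prime, and $P(n)$ is the largest prime factor of $n$, with $P(1)=1$. The functions $\tau,\omega,\mu,\varphi$ have their usual meaning. We write $\|\theta\|$ for the distance from $\theta$ to $\ZZ$, and $\ee(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. If $Z$ is an integer-valued random variable, then $Z_1,Z_2,\ldots$ are independent copies of it, and $\widehat Z(\theta)=\EE\,\ee(\theta Z)$.

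\section{Main result}
Our theorem concerns the quantity that $\Delta$ majorizes in \S\ref{sec:hooley}, namely
\[ \tau_N(m):=\#\{(u,v)\in\NN^2:\ uv=m,\ u,v\le\sqrt N\},\qquad \tau_N(0):=0.\]
In rough terms, it states that $\tau_N$ has bounded mean on the differences of a sumset $\mathcal B+\mathcal C$ with about $\sqrt N$ elements. We need $\mathcal B$ and $\mathcal C$ to have essentially minimal additive energy and sizes differing by a power of $N$, and we need the differences to have a positive level of distribution. We give the applications first. Fix positive integers $c_0,c_1,c_2$, and let $R(n)$ be the number of solutions of
\[ n=c_0x^2+c_1y^3+c_2z^6,\qquad x,y,z\in\NN .\]

\begin{cor}\label{cor:second}
For $X\ge1$ we have $\sum_{n\le X}R(n)^2\ll_{c_0,c_1,c_2}X$.
\end{cor}

\begin{cor}\label{cor:dens}
The integers $n$ with $R(n)>0$ have positive lower density. The same holds within every residue class that contains at least one such integer. In particular, $V_{2,3,6}(X)\asymp X$ for $X\ge3$.
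\end{cor}

The general statement is the following.

\begin{thm}\label{thm:main}
Fix $\gamma\in[0,1/2)$ and $\delta\in(0,1/4]$, and let $N\ge2$. Let $B$ and $C$ be independent random variables with values in $\ZZ\cap[-N/4,N/4]$. Put $A=B+C$ and $M=|A_1-A_2|$. Assume the following.
\begin{itemize}
\item[(i)] $\PP(B_1+B_2=B_3+B_4)\ll N^{\gamma-1}$ and $\PP(C_1+C_2=C_3+C_4)\ll N^{-\gamma}$.
\item[(ii)] $\PP(M\le t)\ll(t/N)^{\delta}$ for $1\le t\le N$.
\item[(iii)] There is a multiplicative function $g\colon\NN\to[0,1]$, with $g(p)=1/p+O(p^{-3/2})$ and $g(p^\nu)\ll p^{-3\nu/4}$, such that
\[ \PP(d\mid M,\ M\le t)=g(d)\PP(M\le t)+O(N^{-2\delta})\qquad(d\le N^{\delta},\ 1\le t\le N).\]
\end{itemize}
Then
\[ \EE\,\tau_N(M)\ll1,\]
where the constant depends only on $\gamma$, $\delta$ and the constants implied in (i)--(iii).
\end{thm}

The corollaries use $\gamma=1/3$. The form $x^2+y^4+z^4$ corresponds to the excluded value $\gamma=1/2$, and we prove nothing new about it. We also do not show that the density in Corollary \ref{cor:dens} exists.

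\subsection{Remark on the proof of Theorem \ref{thm:main}}
This subsection is only an outline. If $M$ has enough large prime factors, then its divisors are evenly spread on the logarithmic scale, and discarding their location costs only a constant. The loss in \eqref{eq:delta} comes from integers with too few large prime factors. When such an integer equals $uv$, one of $u$ and $v$ has fewer large prime factors than a typical integer. By symmetry we may use that factor as a modulus and pass to exponential sums. We then have to bound the mass of $|\widehat A|^2$ near fractions whose denominators $q$ lie in a thin set.

By (i) and the Cauchy--Schwarz inequality, thin sets of denominators carry little mass. On its own this argument loses a factor as large as $(\log N)^{1/2}$, because $q$ runs over many dyadic ranges. The main new step, Lemma \ref{lem:amp}, recovers this loss. Mass at a denominator $q$ also counts, by positivity, towards every multiple of $q$. If the moduli are weighted so as to favour small prime factors heavily, then the mass at those $q$ which have small prime factors is amplified, while the weighted total can still be bounded by the sieve. So the mass is essentially confined to denominators without small prime factors, and their sparsity compensates for the number of dyadic ranges.

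\section{Sieve theory facts}
From here to the end of \S\ref{sec:E} we assume the hypotheses of Theorem \ref{thm:main}. Implied constants may depend on the quantities listed there, and we may suppose that $N$ is large. Put
\[ L=\log N,\qquad \eta=\delta/100,\qquad D=e^{6/\eta}\sqrt N,\qquad \lambda(m)=\PP(M=m)\log(D^2/m)\quad(1\le m\le N).\]
By orthogonality, the Cauchy--Schwarz inequality and (i),
\begin{equation}\label{eq:diag}
\PP(M=0)=\int_0^1|\widehat B|^2|\widehat C|^2\,d\theta\ll N^{-1/2}.
\end{equation}
We have $\log(D^2/m)=12/\eta+\int_m^Ndt/t$. So (iii) and \eqref{eq:diag} give
\begin{equation}\label{eq:level}
\sum_{m:\ d\mid m}\lambda(m)=g(d)\Lambda+O(N^{-2\delta}L)\qquad(d\le N^\delta),
\end{equation}
where $\Lambda=12/\eta+\int_1^N\PP(M\le t)\,dt/t$. By (ii), $\Lambda\ll1$.

We use two standard upper bounds. The first is \cite[Theorem III.3.5]{TenBook}: if $h\colon\NN\to[0,1]$ is multiplicative and $x\ge2$, then
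\begin{equation}\label{eq:hall}
\sum_{n\le x}h(n)\ll\frac{x}{\log x}\exp\Big(\sum_{p\le x}\frac{h(p)}p\Big).
\end{equation}
The second is the upper bound sieve. We take it from Ford \cite[Theorem 2.4]{Ford}; see Gorodetsky \cite[Lemma 3.4]{Gor} for its formulation in terms of random variables.

\begin{lem}\label{lem:sieve}
Let $\mathcal P$ be a set of primes up to $y$ on which $g(p)\le1/2$. Let $(a_m)$ be a finitely supported nonnegative sequence and let $\Lambda'\ge0$. Then
\[ \sum_{m:\ p\nmid m\ \forall p\in\mathcal P}a_m\ll\Lambda'\prod_{p\in\mathcal P}(1-g(p))+\sum_{d}\Big|\sum_{m:\ d\mid m}a_m-g(d)\Lambda'\Big|,\]
where $d\le y$ runs over squarefree products of primes in $\mathcal P$.
\end{lem}

The next lemma bounds averages over $M$ by averages over a model with independent prime factors. The method goes back to Erd\H{o}s \cite{Erd}, Shiu \cite{Shiu}, and Nair and Tenenbaum \cite{NT}. We include a proof because our functions are unbounded on the primes. For $p\le N$ put
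\[ H(p)=\min\{p^\eta,\ 2(L/\log p)^\eta\},\]
and let $G$ be the multiplicative function with $G(p^\nu)=(\nu+1)H(p)^\nu$.

\begin{lem}\label{lem:model}
Let $F\ge0$ be defined on the integers $n$ with $P(n)\le N$, and suppose that $F(ab)\le F(a)G(b)$ whenever $(a,b)=1$. Then
\[ \sum_{m\le N}\lambda(m)F(m)\ll\frac{\Sigma_F}{L},\qquad\text{where}\quad \Sigma_F:=\sum_{P(n)\le N}\frac{\mu^2(n)F(n)}n .\]
\end{lem}

\begin{proof}
Put $Q=N^{\delta/3}$, $u_0=\lceil3/\delta\rceil$, $U=\lfloor L/(2\log L)\rfloor$ and $y_u=N^{1/u}$. Let $m_u$ be the largest divisor of $m$ with $P(m_u)\le y_u$. For $m\le N$ we have $F(m)\le F(1)\tau(m)m^\eta\ll\Sigma_FN^{2\eta}$.

Suppose first that $m_U>Q$. Then $m$ has a divisor $d\in(Q,Q^2]$ with $P(d)\le y_U\le L^3$. By \eqref{eq:level} and Rankin's trick, the sum of $\lambda(m)$ over such $m$ is
\[ \ll Q^{-1/10}\prod_{p\le L^3}\big(1+O(p^{-9/10})\big)+N^{-\delta}\le N^{-\delta/30+o(1)}.\]
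As $2\eta<\delta/30$, these $m$ contribute $O(\Sigma_F/L)$.

For any other $m$, let $u$ be the least integer in $[u_0,U]$ with $m_u\le Q$, and put $a=m_u$. The cofactor $m/a$ has at most $u$ prime factors, all exceeding $y_u$. Hence
\[ F(m)\le F(a)(4u^\eta)^u.\]
If $u>u_0$, then $m/a$ has a divisor $c$, composed of primes in $(y_u,y_{u-1}]$, with $Q<ac\le Q^2$. If $u=u_0$ we put $c=1$. Fix $u$, $a$ and $c$. Then $ac\mid m$, and $m$ has no prime factor $p\le y_u$ with $p\nmid a$. We sieve by those of these primes that have $g(p)\le1/2$, which omits only $O(1)$ of them. Since $acy_u\le N^\delta$, Lemma \ref{lem:sieve} and \eqref{eq:level} bound the sum of $\lambda(m)$ by
\[ \ll\frac uL\,\frac{a}{\varphi(a)}\,g(a)g(c)+QN^{-2\delta}L .\]
There are at most $UQ^2$ triples $(u,a,c)$, and $F(a)(4u^\eta)^u\ll\Sigma_FN^{3\eta}$. So the second term contributes $O(\Sigma_F/L)$ in total.

For the first term put $\sigma=u\log u/(10L)$, so that $\sigma\le1/20$. In both cases $1\ll(ac/Q)^\sigma=(ac)^\sigma u^{-\delta u/30}$. For $p\le y_{u-1}$ we have $p^\sigma\le u^{1/5}$, whence
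\[ \sum_cg(c)c^\sigma\le e^{O(u)}.\]
Let $h(a)=g(a)a^{1+\sigma}/\varphi(a)$. Define a multiplicative function $h_1$ by $h_1(p)=|h(p)-1/p|$ and $h_1(p^\nu)=h(p^\nu)$ for $\nu\ge2$. Then $h(a)$ is at most the sum of $\mu^2(n)h_1(b)/n$ over the factorizations $a=nb$ with $(n,b)=1$. Therefore
\[ \sum_{P(a)\le y_u}F(a)h(a)\le\Sigma_F\exp\Big(\sum_{p\le y_u}\sum_{\nu\ge1}G(p^\nu)h_1(p^\nu)\Big).\]
The terms with $\nu\ge2$ add up to $O(1)$. Also $h_1(p)\ll\sigma u^{1/5}(\log p)/p+p^{\sigma-3/2}$. So the double sum is
\[ \ll1+\sigma u^{1/5}L^\eta\sum_{p\le y_u}\frac{(\log p)^{1-\eta}}p\ll1+u^{1/5+\eta}\log u\ll u .\]
The first term thus contributes $\ll L^{-1}\Sigma_F\sum_ue^{O(u)}u^{(\eta-\delta/30)u}\ll\Sigma_F/L$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Put $r_j=e^{-j}L$, and let $J$ be the largest integer with $r_J\ge1/\eta$. Then $2r_J<6/\eta$. For $0\le j\le J$ let $\Omega_j(n)$ be the number of prime factors of $n$ that exceed $e^{r_j}$, counted with multiplicity. By Mertens' theorem,
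\begin{equation}\label{eq:mertens}
\sum_{e^{r_j}<p\le e^{r_k}}\frac1p=j-k+O(1)\qquad(0\le k\le j\le J).
\end{equation}
Define completely multiplicative weights by
\[ w_k(n)=(3/4)^{\Omega_k(n)/2}.\]
For $s\ge1$ and a nonnegative function $w$ put
\[ T(s;w)=\sum_{d\le De^{-s}}w(d)\,\PP(d\mid M,\ M\le dDe^s).\]
Finally, fix a smooth function $\phi\ge0$ supported in $[1,2]$ with $\int\phi=1$. Put $\phi_j(t)=\phi(t/r_j)/r_j$ and
\[ E_{k,j}(m)=\sup_{t\in\RR}\Big|\sum_{d\mid m}w_k(d)\,(\phi_{j+1}-\phi_j)(t-\log d)\Big|.\]
The following two estimates are proved in \S\ref{sec:T} and \S\ref{sec:E}.

\begin{proposition}\label{prop:T}
Let $0\le k\le j\le J$ and $r_j\le s\le2r_j$. For every $\varepsilon>0$ we have $T(s;w_k)\ll_\varepsilon e^{\varepsilon j-k/8}$.
\end{proposition}

\begin{proposition}\label{prop:E}
For $0\le k\le j<J$ we have
\[ \sum_{m\le N:\ \Omega_j(m)\ge3j/2}\lambda(m)E_{k,j}(m)\ll e^{6k/5-j/15}.\]
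\end{proposition}

Let $1\le m\le N$. Let $k=k(m)$ be the largest index in $[1,J]$ with $\Omega_k(m)<3k/2$, and put $k(m)=0$ if there is none. In either case, every factorization $m=uv$ has a factor with $\Omega_k\le3k/4$. On that factor $w_k\ge(3/4)^{3k/8}\ge e^{-k/9}$. Put
\[ W_k(m,s)=\sum_{\substack{uv=m\\ u\le De^{-s},\ v\le De^s}}w_k(u).\]
On the support of $\phi_J$ we have $De^{\pm s}\ge\sqrt N$. By the symmetry between $u$ and $v$ in the definition of $\tau_N$,
\begin{equation}\label{eq:sym}
\tau_N(m)\le2e^{k/9}\int W_k(m,s)\phi_J(s)\,ds .
\end{equation}
A divisor $d$ is counted in $W_k(m,s)$ exactly when $\log(m/D)\le s+\log d\le\log D$. So for every $j$,
\[ \int W_k(m,s)\phi_j(s)\,ds=\int_{\log(m/D)}^{\log D}\ \sum_{d\mid m}w_k(d)\phi_j(t-\log d)\,dt .\]
The range of $t$ has length $\log(D^2/m)$. Put $j_k=\min\{30k,J\}$. Telescoping from $J$ down to $j_k$ gives
\begin{equation}\label{eq:tele}
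\int W_k(m,s)\phi_J(s)\,ds\le\int W_k(m,s)\phi_{j_k}(s)\,ds+\log(D^2/m)\sum_{30k\le j<J}E_{k,j}(m).
\end{equation}
Every $j$ in the last sum satisfies $j>k$ or $j=0$. Hence $\Omega_j(m)\ge3j/2$, by the choice of $k$.

We multiply \eqref{eq:sym} by $\PP(M=m)$, insert \eqref{eq:tele}, and sum over $m$ according to the value of $k(m)$. Since $\sum_{m\ge1}\PP(M=m)W_k(m,s)\le T(s;w_k)$, the two propositions give
\[ \EE\,\tau_N(M)\ll_\varepsilon\sum_{k\ge0}e^{k/9}\Big(e^{30\varepsilon k-k/8}+\sum_{j\ge30k}e^{6k/5-j/15}\Big).\]
Take $\varepsilon=10^{-4}$. The series converges because $1/9+30\varepsilon<1/8$ and $1/9+6/5<2$. This proves the theorem.

\section{Bounding \texorpdfstring{$T$}{T}}\label{sec:T}
\subsection{Passage to the circle}
The following relation between divisors and major arcs is familiar from the circle method; compare Br\"udern's pruning lemma \cite{Bru}. We need it in both directions.

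\begin{lem}\label{lem:fourier}
Let $Z$ be a bounded integer-valued random variable. For $d\in\NN$ and $V\ge2$,
\[ \PP\big(d\mid Z_1-Z_2,\ |Z_1-Z_2|\le dV\big)\asymp V\int_{\theta\in[0,1]:\ \|d\theta\|\le1/V}|\widehat Z(\theta)|^2\,d\theta,\]
with absolute constants.
\end{lem}

\begin{proof}
For any summable sequence $(\kappa_v)_{v\in\ZZ}$ we have
\[ \sum_v\kappa_v\PP(Z_1-Z_2=dv)=\int_0^1|\widehat Z(\theta)|^2\sum_v\kappa_v\ee(-vd\theta)\,d\theta .\]
For the upper bound take $\kappa_v=\big(\sin(\pi v/2V)/(\pi v/2V)\big)^2$, which is $\gg1$ for $|v|\le V$. By Poisson summation, the inner sum is $O(V)$ and vanishes unless $\|d\theta\|\le1/V$. For the lower bound take $\kappa_v=\max\{0,1-|v|/\lfloor V/2\rfloor\}$. The inner sum is then a Fej\'er kernel. It is nonnegative, and it is $\gg V$ when $\|d\theta\|\le1/V$.
\end{proof}

For $\theta\in[0,1]$ let $q=q(\theta)$ be the least positive integer with $\|q\theta\|\le1/D$. By Dirichlet's theorem $q\le D$. Put
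\[ K=K(\theta)=\min\Big\{\frac Dq,\ \frac1{D\|q\theta\|}\Big\}\in[1,D],\qquad d\xi(\theta)=DK(\theta)|\widehat A(\theta)|^2\,d\theta .\]
Write $\|q\theta\|=|q\theta-a|$. Then $(a,q)=1$ by minimality. Let $s\ge1$, and suppose that $d\le De^{-s}$ and $|d\theta-b|\le e^{-s}/D$ with $b\in\ZZ$. Then $|da-bq|\le2e^{-s}<1$. So $d=qn$ and $b=an$ for some $n\in\NN$, and the two conditions on $d$ say that $n\le Ke^{-s}$. Conversely, every such $n$ gives an admissible $d$. Lemma \ref{lem:fourier} with $V=De^s$ therefore shows that, for completely multiplicative $w\ge0$,
\begin{equation}\label{eq:T}
T(s;w)\asymp\int w(q)\Big(\frac1{Ke^{-s}}\sum_{n\le Ke^{-s}}w(n)\Big)\,d\xi .
\end{equation}
For $1\le i\le J$ we put
\[ \Gamma_i=\{\theta\in[0,1]:\ r_i\le\log K(\theta)<r_{i-1}\}.\]

\subsection{Amplification at small primes}
Let $\Theta_i$ be the completely multiplicative function with
\[ \Theta_i(p)=\max\big\{1,\ \min\{\log p,\ r_i/\log p\}\big\}^{\eta}.\]
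Thus $1\le\Theta_i(p)\le H(p)$ for $p\le N$, and $\Theta_i(p)=1$ for $p>e^{r_i}$.

\begin{lem}\label{lem:amp}
For $1\le i\le J$ we have $\int_{\Gamma_i}\Theta_i(q)\,d\xi\ll e^i$.
\end{lem}

\begin{proof}
Write $r=r_i$, $\Theta=\Theta_i$ and $\Pi=\exp\big(\sum_p(\Theta(p)-1)/p\big)$. We first show that
\begin{equation}\label{eq:Theta}
\sum_{n\le x}\Theta(n)\ll\Pi x\quad(x>0),\qquad\qquad\sum_{n\le x}\Theta(n)\gg\Pi x\quad(x\ge e^{r/2}).
\end{equation}
The function $\beta=\Theta*\mu$ is nonnegative, and the sum in question equals $\sum_b\beta(b)\lfloor x/b\rfloor$. Note that $\sum_p\Theta(p)^2/p^2\ll1$. The upper bound follows from
\[ \sum_b\frac{\beta(b)}b=\prod_p\Big(1+\frac{\Theta(p)-1}{p-\Theta(p)}\Big)\ll\Pi .\]
For the lower bound let $\kappa>0$ be a small constant, and give the weight $\beta(b)/b$ to each squarefree $b$ whose prime factors are at most $e^{\kappa r}$. The total weight is $\gg_\kappa\Pi$, because $\sum_{e^{\kappa r}<p\le e^r}\Theta(p)/p\ll_\kappa1$. The weighted mean of $\log b$ is at most
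\[ \sum_{p\le e^{\kappa r}}\Big(\frac r{\log p}\Big)^\eta\frac{\log p}p\ll\kappa^{1-\eta}r .\]
Choose $\kappa$ so that this mean is at most $r/4$. By Markov's inequality at least half of the weight lies on $b\le e^{r/2}$. This gives \eqref{eq:Theta}.

If $1\le s\le r/2$ and $\theta\in\Gamma_i$, then $Ke^{-s}\ge e^{r/2}$. So \eqref{eq:T} and \eqref{eq:Theta} give
\begin{equation}\label{eq:amplow}
\int_1^{r/2}T(s;\Theta)\,ds\gg r\,\Pi\int_{\Gamma_i}\Theta(q)\,d\xi .
\end{equation}
We now bound the left-hand side from the definition of $T$. By \eqref{eq:diag} and \eqref{eq:Theta}, the event $M=0$ contributes $\ll N^{-1/2}\int_1^\infty\Pi De^{-s}\,ds\ll\Pi$. If $M=m\ge1$, each divisor of $m$ is counted for a set of $s$ of length at most $\log(D^2/m)$. By Lemma \ref{lem:model}, these terms contribute at most
\[ \sum_{m\le N}\lambda(m)\sum_{d\mid m}\Theta(d)\ll\frac1L\prod_{p\le N}\Big(1+\frac{1+\Theta(p)}p\Big)\ll L\Pi .\]
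Comparing with \eqref{eq:amplow}, the factor $\Pi$ cancels and leaves the bound $L/r=e^i$.
\end{proof}

\subsection{Thin sets of denominators}
Fix an integer $i_0$ with $e^{1-i_0}\le(1/2-\gamma)/4$. The next lemma is the only place where we use $\gamma<1/2$.

\begin{lem}\label{lem:thin}
Let $i_0\le i\le J$, and let $h\colon\NN\to[0,1]$ be multiplicative. Then
\[ \int_{\Gamma_i}h(q)\,d\xi\ll(e^{-i}\mathcal H)^{1/2},\qquad\text{where}\quad\mathcal H:=\exp\Big(\sum_{p\le N}\frac{h(p)^2}p\Big).\]
\end{lem}

\begin{proof}
By (i), $\int_0^1|\widehat B|^4\ll N^{\gamma-1}$. Since $\widehat A=\widehat B\widehat C$ and $D^2\ll N$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\Big(\int_{\Gamma_i}h(q)\,d\xi\Big)^2\ll N^\gamma\int_{\Gamma_i}h(q)^2K^2|\widehat C|^4\,d\theta .
\end{equation}
Cover $\Gamma_i$ by the $O(r_i)$ sets on which $e^t\le K<e^{t+1}$, where $t$ is an integer with $0\le t<r_{i-1}$. Then $e^t\le N^{(1/2-\gamma)/4}\le N^{1/8}$. On such a set, $q\le De^{-t}$ and $\|q\theta\|\le1/(De^t)$. Put $C^*=C_1+C_2-C_3-C_4$. By Lemma \ref{lem:fourier} with $Z=C_1+C_2$ and $V=De^t$, the set contributes
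\[ \ll\frac{e^t}D\sum_{d\le De^{-t}}h(d)^2\,\PP(d\mid C^*)\le\frac{e^t}D\Big(\PP(C^*=0)\sum_{d\le De^{-t}}h(d)^2+\max_{n\le N}\tau(n)\Big)\]
to the last integral in \eqref{eq:cs}. By (i), \eqref{eq:hall} and the divisor bound, this is
\[ \ll N^{-\gamma}\mathcal H/L+N^{-1/2+(1/2-\gamma)/2}\ll N^{-\gamma}\mathcal H/L .\]
The lemma follows on summing over $t$, as $r_i/L=e^{-i}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:T}}
Let $0<\varepsilon<1$. We claim that, for $1\le i\le J$,
\begin{equation}\label{eq:claim}
\int_{\Gamma_i}w_k(q)\,d\xi\ll_\varepsilon e^{2\varepsilon i-\min\{i,k\}/8}.
\end{equation}
For $i<i_0$ this follows from Lemma \ref{lem:amp}, because $w_k\le1\le\Theta_i$. For $i\ge i_0$ put $h=w_k\Theta_i^{-\varepsilon}$. We have
\[ \sum_{p\le e^{r_i}}\frac{h(p)^2}p\le\sum_p\frac1{p(\log p)^{2\varepsilon\eta}}+\sum_{p\le e^{r_i}}\frac1p\Big(\frac{\log p}{r_i}\Big)^{2\varepsilon\eta}\ll_\varepsilon1,\]
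while \eqref{eq:mertens} gives
\[ \sum_{e^{r_i}<p\le N}\frac{h(p)^2}p=i-\frac{\min\{i,k\}}4+O(1).\]
Hence $\int_{\Gamma_i}h(q)\,d\xi\ll_\varepsilon e^{-\min\{i,k\}/8}$ by Lemma \ref{lem:thin}. Pointwise we have $w_k\le\Theta_i^\varepsilon h^{1-\varepsilon}$. So H\"older's inequality and Lemma \ref{lem:amp} bound the left-hand side of \eqref{eq:claim} by $O_\varepsilon(e^{\varepsilon i-(1-\varepsilon)\min\{i,k\}/8})$, which proves the claim.

Now let $r_j\le s\le2r_j$. Only those $\theta$ with $K\ge e^s$ contribute to \eqref{eq:T}. Since $\log K\le\log D<r_0$, each of them lies in some $\Gamma_i$ with $1\le i\le j$. Put $x=Ke^{-s}$. If $i\ge k$ we use the trivial bound $x^{-1}\sum_{n\le x}w_k(n)\le1$. If $i<k$, then $s\le2r_i/e$ and so $\log x\ge r_i/4$. In that case \eqref{eq:hall} and Mertens' theorem give
\[ \frac1x\sum_{n\le x}w_k(n)\ll e^{-(1-\sqrt3/2)(k-i)}\le e^{-(k-i)/8}.\]
Inserting these bounds and \eqref{eq:claim} into \eqref{eq:T}, we obtain
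\[ T(s;w_k)\ll_\varepsilon\sum_{i\le j}e^{2\varepsilon i-k/8}\ll_\varepsilon e^{2\varepsilon j-k/8}.\]
As $\varepsilon$ is arbitrary, the proposition follows.

\section{Bounding \texorpdfstring{$E$}{E}}\label{sec:E}
\subsection{Divisor sums against a function of mean zero}
Put $\zeta=6/5$. The proof of the next lemma adapts the recursion for moments of divisor counts used by Tenenbaum \cite{Ten85} and by Hall and Tenenbaum \cite{HT}. La Bret\`eche and Tenenbaum \cite{BT12} applied that method to sums twisted by a character or by $\mu$. Here the cancellation comes from the test function.

\begin{lem}\label{lem:osc}
Let $\psi\colon\RR\to\RR$ be smooth and compactly supported, with $\int\psi=0$. Let $r\ge1$, let $I\ge0$ be an integer, and let $\mathcal S$ be the set of squarefree integers whose prime factors satisfy $r<\log p\le e^Ir$. For every $\varepsilon>0$,
\[ \sum_{n\in\mathcal S}\frac{\zeta^{\omega(n)}}n\ \sup_{t\in\RR}\Big|\sum_{d\mid n}\psi\Big(t-\frac{\log d}r\Big)\Big|\ll_{\psi,\varepsilon}e^{(\zeta+\varepsilon)I}.\]
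\end{lem}

\begin{proof}
For the primes in question put $x_p=(\log p)/r\in(1,e^I]$. Let $\mathcal X$ be the Poisson process with intensity $\zeta/p$ at $x_p$. Its total intensity is $\zeta I+O(1)$. Starting from $\psi$, apply the operation
\[ f\mapsto f^+:=f+f(\cdot-x)\]
once for each point $x$ of $\mathcal X$, and call the result $f_{\mathcal X}$. The order of the operations is immaterial. For $n\in\mathcal S$, the probability that $\mathcal X=\{x_p:p\mid n\}$ is $\asymp e^{-\zeta I}\zeta^{\omega(n)}/n$. So we need to prove that $\EE\|f_{\mathcal X}\|_\infty\ll e^{\varepsilon I}$. We have $\|f\|_\infty\le\|f\|_b+\|f'\|_b$ for $b\ge1$, and $\psi'$ satisfies the same hypotheses as $\psi$. It is therefore enough to show, for each even $b\ge6$, that
\begin{equation}\label{eq:Lb}
\EE\|f_{\mathcal X}\|_b\ll e^{2I/b}.
\end{equation}
For the rest of the proof, constants depend only on $\psi$ and $b$.

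\emph{Layers.} Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with $\sum_{i\in\ZZ}\chi(t-i)=1$. Then $\rho_i(x)=\chi(\log x-i)/x$ is a probability density. Writing $S=e^i$, it is supported in $[S/e,eS]$ and satisfies $\rho_i\ll S^{-1}$ and $\rho_i'\ll S^{-2}$. For $1\le i\le I-1$, the prime number theorem and partial summation give
\begin{equation}\label{eq:pnt}
\sum_{x_p\le t}\frac{\chi(\log x_p-i)}p=\int_0^t\rho_i(x)\,dx+O(S^{-3})\qquad(t>0).
\end{equation}
Let $i_1$ be a large absolute constant. We write $\mathcal X$ as a union of independent Poisson processes: a layer of intensity $\zeta\chi(\log x_p-i)/p$ for each $i_1\le i\le I-1$, and a remainder of total intensity $O(1)$. One operation at most doubles any norm. Hence the remainder costs a factor $O(1)$ in \eqref{eq:Lb}, and we omit it.

Layer $i$ consists of a Poisson number of independent, identically distributed points. By \eqref{eq:pnt}, the mean number of points is $\zeta_i=\zeta+O(S^{-3})$, and the distribution function of a point $x$ is within $O(S^{-3})$ of that of $\rho_i$. So $x$ can be coupled with a point $\widetilde x$ of density $\rho_i$ in such a way that $\EE|x-\widetilde x|\ll S^{-2}$.

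\emph{One point.} Let $f$ be a fixed sum of $\ell$ translates of $\psi$, and let $x$ be a random point of layer $i$. We claim that
\begin{align}
\EE\|f^+\|_2&\le\sqrt2\,\|f\|_2+O(S^{-3/2}\ell),\label{eq:step2}\\
\EE\|f^+\|_b&\le3^{1/b}\|f\|_b+O\big(S^{1/b-1/2}\|f\|_2+S^{-3/2}\ell\big).\label{eq:stepb}
\end{align}
Replacing $x$ by $\widetilde x$ changes the left-hand sides by $O(S^{-2}\ell)$, so we may assume that $x$ has density $\rho_i$. Since $\int\psi=0$, the functions $\EE\,\psi(\cdot\pm x)$ are $O(S^{-2})$, and they are supported in intervals of length $O(S)$. Thus $\EE f(\cdot\pm x)$ has norm $O(S^{-3/2}\ell)$ in both $L^2$ and $L^b$. Expanding the square gives
\[ \EE\|f^+\|_2^2\le2\|f\|_2^2+O(S^{-3/2}\ell\|f\|_2),\]
and \eqref{eq:step2} follows. In the same way,
\[ \EE\|f^+\|_b^b=2\|f\|_b^b+\sum_{c=1}^{b-1}\binom bc\,\EE\int f(t)^{b-c}f(t-x)^c\,dt .\]
The terms $c=1$ and $c=b-1$ are $\ll\|f\|_b^{b-1}S^{-3/2}\ell$. For $2\le c\le b-2$ we use $\rho_i\ll S^{-1}$ and interpolate between $L^2$ and $L^b$. Such a term is
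\[ \ll S^{-1}\|f\|_{b-c}^{b-c}\|f\|_c^c\le\big(S^{1/b-1/2}\|f\|_2\big)^{2b/(b-2)}\,\|f\|_b^{\,b(b-4)/(b-2)}.\]
In each of these bounds the exponents add up to $b$. Young's inequality now gives
\[ \EE\|f^+\|_b^b\le3\|f\|_b^b+O\big((S^{1/b-1/2}\|f\|_2)^b+(S^{-3/2}\ell)^b\big),\]
and \eqref{eq:stepb} follows on taking $b$-th roots.

\emph{Iteration.} Let $\alpha_i$, $\beta_i$ and $\ell_i$ be the expectations of $\|f\|_b$, $\|f\|_2$ and $\ell$ after the layers up to $i$ have been applied. They are $O(1)$ for $i=i_1-1$. If layer $i$ has $n$ points, we apply \eqref{eq:step2} and \eqref{eq:stepb} $n$ times. Each step at most doubles $\|f\|_2$ and $\ell$, so the accumulated error is at most $n2^n$ times the error term of the first step. Averaging over $n$, we find that $\ell_i=e^{\zeta_i}\ell_{i-1}$ and
\begin{align*}
\beta_i&\le e^{(\sqrt2-1)\zeta_i}\beta_{i-1}+O(e^{-3i/2}\ell_{i-1}),\\
\alpha_i&\le e^{(3^{1/b}-1)\zeta_i}\alpha_{i-1}+O\big(e^{i/b-i/2}\beta_{i-1}+e^{-3i/2}\ell_{i-1}\big).
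\end{align*}
As $\sum_i|\zeta_i-\zeta|\ll1$, we get $\ell_i\ll e^{6i/5}$. Next, $\beta_i\ll e^{i/2}$ because $(\sqrt2-1)\zeta<1/2$. Finally, $\alpha_i\ll e^{2i/b}$ because $(3^{1/b}-1)\zeta<2/b$. This proves \eqref{eq:Lb}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:E}}
Since $w_k\le1$, we have $E_{k,j}(ab)\le E_{k,j}(a)\tau(b)$ for coprime $a$ and $b$. Also $\zeta\le H(p)$ for $e^{r_j}<p\le N$, because $r_j\ge1/\eta$. So Lemma \ref{lem:model} applies to
\[ F(n)=\zeta^{\Omega_j(n)}E_{k,j}(n).\]
Write a squarefree $n$ with $P(n)\le N$ as $n_1n_2n_3$, where the prime factors of $n_1$, $n_2$ and $n_3$ lie in $[2,e^{r_j}]$, $(e^{r_j},e^{r_k}]$ and $(e^{r_k},N]$ respectively. Then
\[ F(n)\le2^{\omega(n_1)}\cdot\zeta^{\omega(n_2)}E_{k,j}(n_2)\cdot(2\zeta)^{\omega(n_3)}.\]
On the divisors of $n_2$ we have $w_k=1$. Moreover $(\phi_{j+1}-\phi_j)(t)=\psi(t/r_j)/r_j$, where $\psi(t)=e\phi(et)-\phi(t)$ has integral zero. Lemma \ref{lem:osc} with $r=r_j$ and $I=j-k$, together with Mertens' theorem, gives
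\[ \frac{\Sigma_F}L\ll_\varepsilon\frac1L\cdot r_j^2\cdot\frac{e^{(\zeta+\varepsilon)(j-k)}}{r_j}\cdot e^{2\zeta k}\le e^{(\zeta-1+\varepsilon)j+\zeta k}.\]
The sum in the proposition is at most $\zeta^{-3j/2}\sum_m\lambda(m)F(m)$. Since $\frac32\log\frac65>0.273$, the choice $\varepsilon=1/200$ completes the proof.

\section{Proofs of corollaries}
In this section, implied constants may depend on $c_0,c_1,c_2$.

\subsection{Proof of Corollary \ref{cor:second}}
Put $Y=\lfloor X^{1/3}\rfloor$, $Z=\lfloor X^{1/6}\rfloor$ and $N=4(c_0+c_1+c_2)^2X$. Choose $y\in\{1,\ldots,Y\}$ and $z\in\{1,\ldots,Z\}$ uniformly and independently, and let $B=c_1y^3$ and $C=c_2z^6$. Then $M=|\Phi|$, where
\[ \Phi=c_1(y_1^3-y_2^3)+c_2(z_1^6-z_2^6).\]
We check the hypotheses of Theorem \ref{thm:main} with $\gamma=1/3$ and $\delta=1/36$.

For fixed $k\ge3$, the equation $n_1^k+n_2^k=n_3^k+n_4^k$ has $O_k(W^2)$ solutions in positive integers up to $W$. See Hooley \cite{Hoo80} for $k=3$, and Skinner and Wooley \cite{SW} for general $k$. The two probabilities in (i) are therefore $\ll Y^{-2}\ll N^{-2/3}$ and $\ll Z^{-2}\ll N^{-1/3}$.

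For fixed $y_2,z_1,z_2$ and $t\ge1$, there are $O(t^{1/3})$ values of $y_1$ with $|\Phi|\le t$. This gives (ii).

For (iii), let $g(d)$ be the proportion of $(y_1,y_2,z_1,z_2)\in(\ZZ/d\ZZ)^4$ with $\Phi\equiv0\pmod d$. This function is multiplicative. Let $\mathcal R$ be the set of integer points in $[1,Y]^2\times[1,Z]^2$ with $|\Phi|\le t$. As $\Phi$ is monotone in each variable, a line parallel to a coordinate axis meets $\mathcal R$ in a set of consecutive points. In each direction at most $Y^2Z$ such lines meet $\mathcal R$. So if two residue classes modulo $d$ differ in one coordinate only, the numbers of points of $\mathcal R$ in them differ by at most $Y^2Z$. Hence each class contains $|\mathcal R|/d^4+O(Y^2Z)$ points, and
\[ \PP(d\mid M,\ M\le t)=g(d)\PP(M\le t)+O(d^4/Z).\]
For $d\le N^{1/36}$ the error is $O(N^{-1/18})$, as required.

It remains to estimate $g$. With $S_k(q,a)=\sum_{n=1}^q\ee(an^k/q)$, orthogonality gives
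\[ g(p^\nu)=p^{-\nu}\Big(1+\sum_{j=1}^{\nu}p^{-4j}\sum_{\substack{a\bmod p^j\\ p\nmid a}}|S_3(p^j,c_1a)|^2\,|S_6(p^j,c_2a)|^2\Big).\]
We have $S_k(q,a)\ll_kq^{1-1/k}$ for $(a,q)=1$, and $S_k(p,a)\ll_kp^{1/2}$ for $p\nmid a$ \cite[Theorem 4.2 and Lemma 4.3]{VauBook}. So the term $j=1$ is $O(1/p)$, and every other term is $O(1)$. Thus $g(p)=1/p+O(p^{-2})$ and $g(p^\nu)\ll\nu p^{-\nu}\ll p^{-3\nu/4}$, which completes the verification of (iii).

The sum $\sum_{n\le X}R(n)^2$ is at most the number of solutions of $c_0(x_2^2-x_1^2)=\Phi$ in positive integers with $x_i\le X^{1/2}$, $y_i\le Y$ and $z_i\le Z$. If $x_1=x_2$, then $M=0$. Otherwise $M=uv$ with $u=c_0|x_2-x_1|$ and $v=x_1+x_2$. Both factors are at most $\sqrt N$, and they determine $\{x_1,x_2\}$. By \eqref{eq:diag} and Theorem \ref{thm:main},
\[ \sum_{n\le X}R(n)^2\le(YZ)^2\big(X^{1/2}\,\PP(M=0)+2\,\EE\,\tau_N(M)\big)\ll X .\]

\subsection{Proof of Corollary \ref{cor:dens}}
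Suppose that the class $a\bmod q$ contains $c_0x_0^2+c_1y_0^3+c_2z_0^6$. Counting the triples congruent to $(x_0,y_0,z_0)$ modulo $q$, we see that the sum of $R(n)$ over $n\le X$ in this class is $\gg_qX$ for large $X$. By the Cauchy--Schwarz inequality and Corollary \ref{cor:second},
\[ \#\{n\le X:\ n\equiv a\bmod q,\ R(n)>0\}\gg_q\frac{X^2}{\sum_{n\le X}R(n)^2}\gg X .\]
The first assertion is the case $q=1$.

\end{document}
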